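\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{qs}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Eb}{\overline E}

\begin{document}

\title[Stratified bundles on $\mathcal A_g$]
{Stratified bundles on $\mathcal A_g$ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all stratified bundles on the moduli stack $\cA_g$ of
principally polarized abelian varieties of dimension $g\geq2$ over an
algebraically closed field of characteristic $p>0$. Each of them becomes
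trivial after adding a level structure prime to $p$. No condition at
infinity is imposed. We also obtain finiteness of monodromy on non-compact
PEL Shimura varieties of types A and C and of higher rank. The proof uses
the curves in the toroidal boundary that are contracted in the Satake
compactification.
\end{abstract}
\maketitle

\section{Introduction and plan}

A stratified bundle on a smooth variety in characteristic $p$ is a coherent
sheaf with an action of the full ring of differential operators.
Equivalently, it is a vector bundle with an infinite sequence of successive
Frobenius descents \cite{Gi}. These objects take the place of flat
connections. They form a Tannakian category, so each has a monodromy group,
which is an algebraic group and is in general infinite \cite{dS}. There is
no topological fundamental group to classify them, and the basic problem is
to decide how far they are controlled by finite \'etale covers.

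For projective varieties, Gieseker \cite{Gi} conjectured that all stratified
bundles are trivial if the \'etale fundamental group is trivial. Esnault and
Mehta \cite{EM} proved this. Open varieties are harder, because of irregular
singularities at infinity; see \cite{Es}. Kindler \cite{Ki} showed that a
bundle with finite monodromy is regular singular exactly when a tame cover
trivializes it. The result closest to ours is due to Esnault and Srinivas
\cite{ES}. They extend the theorem of \cite{EM} to the regular locus of a
normal projective variety over $\overline{\mathbb F}_p$, when this locus is
simply connected. Neither theorem applies to $\cA_g$, which carries the
infinite tower of level covers.

Over $\mathbb C$, the flat algebraic bundles on $\cA_g$ are known for
$g\geq2$. They are regular singular because the Satake boundary has
codimension $g$ \cite{De}. By Bass, Milnor and Serre \cite{BMS}, their
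monodromy is therefore built from algebraic representations of $\Sp_{2g}$
and representations of the groups $\Sp(2g,\Z/n)$.

Our main result solves the corresponding problem in characteristic $p$, for
every $p$ and every algebraically closed ground field: only the
representations of $\Sp(2g,\Z/n)$ with $p\nmid n$ occur. We do not settle
the extension of Gieseker's conjecture to arbitrary open varieties. Our
method also fails for the moduli space of curves, whose boundary fibres have
positive cotangent directions. This leaves the following open.

\begin{qs}
Does every stratified bundle on $\mathcal M_g$ have finite monodromy if $g$
is large?
\end{qs}

Our approach is a version of the Koecher principle. Each boundary divisor of
a toroidal compactification is covered by complete curves that map to points
of the Satake compactification. On such a curve a fixed boundary divisor has
negative degree, while the logarithmic cotangent bundle is an iterated
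extension of trivial line bundles after a finite cover. Together these facts
bound the poles created by logarithmic differential operators, independently
of their order. So the singularities are regular.

The exponents of a regular singular bundle are $p$-adic integers, and they
satisfy a residue formula on the same curves. Negativity forces them to be
rational. The bundle then extends over the boundary at a higher level, where
\cite{EM} applies. The formalism of exponents is that of Gieseker and
Kindler. The residue formula is an analogue of the one in
\cite[Appendix~B]{EV}, and our use of a $\Q$-linear functional to detect
irrational exponents is in the spirit of Brieskorn's proof of the monodromy
theorem \cite{Br}.

In \S\ref{s:main} we state the theorems and deduce them from three
propositions. The curves are constructed in \S\ref{s:curves}. Pole orders are
treated in \S\ref{s:poles} and exponents in \S\ref{s:exp}. The appendix
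contains the local facts on differential operators that we need.

\subsection*{Notation}
\ \par\smallskip
\noindent\begin{tabular}{lp{10cm}}
$k$ & algebraically closed field of characteristic $p>0$\\
$\cA_g$ & moduli stack over $k$ of principally polarized abelian varieties
of dimension $g$\\
$\cA_g(n)$ & its cover with symplectic level $n$ structure, $n\geq3$,
$p\nmid n$\\
$(X,D)$ & smooth connected projective variety over $k$ with a simple normal
crossings divisor $D=D_1+\dots+D_s$\\
$U$ & the complement $X\setminus D$, with inclusion $\iota\colon U\to X$\\
$\cD$ & sheaf of differential operators on $X$ that preserve all powers of
the ideal of each $D_i$\\
$\cD_{\leq m}$ & operators in $\cD$ of order at most $m$
\end{tabular}
\smallskip

A stratified bundle has \emph{finite monodromy} if it becomes trivial on a
finite \'etale cover. A \emph{lattice} for a stratified bundle $E$ on $U$ is
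a reflexive coherent subsheaf of $\iota_*E$ that restricts to $E$. It is
determined by its stalks at the generic points of $D$, and it is locally
free outside a closed set of codimension at least $3$ in $X$. The bundle $E$
is \emph{regular singular} if it has a $\cD$-stable lattice. The exponents
of such a lattice are recalled in the appendix.

A vector bundle on a curve is \emph{unipotent} if it is an iterated
extension of trivial line bundles. A \emph{test curve} for $D_i$ is a
$k$-morphism $\nu\colon C\to D_i$, where $C$ is a smooth connected projective
curve over an algebraically closed extension of $k$, which sends the generic
point of $C$ to the generic point of $D_i$. We write $R\cdot C$ for the degree
of the pull-back of a divisor $R$. Note that $D_j\cdot C\geq0$ for $j\neq i$.

\section{Main theorems}\label{s:main}

\begin{thm}\label{main}
Let $g\geq2$. Every stratified bundle on $\cA_g(n)$ becomes trivial on
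$\cA_g(nm)$ for some $m$ prime to $p$. The tensor category of stratified
bundles on $\cA_g$ is equivalent to the category of finite-dimensional
representations over $k$, with open kernel, of
$\prod_{\ell\neq p}\Sp(2g,\Z_\ell)$.
\end{thm}

\begin{thm}\label{pel}
Consider a PEL moduli problem of type A or C for which $p$ is a good prime
in the sense of \cite{La}, with principal level $n\geq3$ prime to $p$.
Suppose that the adjoint group is $\Q$-simple, isotropic over $\Q$ and of
real rank at least $2$. Then every stratified bundle on a connected
component of the fibre over $k$ has finite monodromy.
\end{thm}

Both theorems follow from a general criterion. We say that $(X,D)$ satisfies
\emph{condition} (K) if there is a divisor $Z=\sum z_jD_j$, with positive
integers $z_j$, that has the following property. For every $i$ and every
closed subset $T\subset D_i$ of codimension at least $2$ in $D_i$, there is
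a test curve $\nu\colon C\to D_i\setminus T$ such that
\begin{itemize}
\item[(K1)] $Z\cdot C<0$;
\item[(K2)] $\nu^*\Omega^1_X(\log D)$ is unipotent.
\end{itemize}

\begin{thm}\label{crit}
If $(X,D)$ satisfies condition \textup{(K)}, then every stratified bundle on
$U$ is regular singular and all its exponents lie in $\Q\cap\Z_p$.
\end{thm}

\begin{proof}
This is the combination of Propositions~\ref{poles} and~\ref{rational}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X(n)$ be the toroidal compactification of $\cA_g(n)$ chosen in
\S\ref{s:curves}. It satisfies (K) by Proposition~\ref{curves}. By
Theorem~\ref{crit}, a stratified bundle $E$ on $\cA_g(n)$ has a $\cD$-stable
lattice with exponents in $\Q\cap\Z_p$. There are finitely many exponents,
so they have a common denominator $m$ prime to $p$.

Define $X(nm)$ by the same cone decomposition. The map $X(nm)\to X(n)$ is
finite, \'etale over the interior, and tamely ramified of index $m$ along
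every boundary divisor. By Lemma~\ref{extend}, the pull-back of $E$ extends
to a stratified bundle on $X(nm)$.

We claim that $X(nm)$ is simply connected. It is the special fibre of a
smooth projective scheme over the Witt ring $W(k)$. Specialization of
fundamental groups is surjective \cite[X, \S2]{SGA1}, so it is enough to
treat the complex toroidal compactification. Its fundamental group is the
quotient of the principal congruence subgroup $\Gamma(nm)$ by the loops
around the boundary divisors. The divisors of torus rank $1$ contribute the
$nm$-th powers of the transvections in all primitive vectors of $\Z^{2g}$.
For $g\geq2$ these generate $\Gamma(nm)$ \cite{Me,BMS}, which proves the
claim.

Every stratified bundle on a smooth projective simply connected variety over
$k$ is trivial \cite{EM}. Hence $E$ is trivial on $\cA_g(nm)$.

For the second assertion, recall that $\cA_g(n)\to\cA_g$ is a connected
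$\Sp(2g,\Z/n)$-torsor \cite[Ch.~IV]{FC}. Morphisms between trivial stratified
bundles on a connected variety are constant matrices. By descent, the
stratified bundles on $\cA_g$ that are trivial on $\cA_g(n)$ therefore form
the category of representations of $\Sp(2g,\Z/n)$. By the first assertion
these categories exhaust all stratified bundles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pel}]
Proposition~\ref{curves} covers this case as well. As above, the bundle
extends to a connected component $X'$ of a smooth projective toroidal
compactification of some level $nm$ prime to $p$. In characteristic $0$, the
fundamental group of the corresponding component is a quotient of an
irreducible lattice of real rank at least $2$. The kernel contains
non-trivial unipotent elements, namely the boundary loops. By Margulis'
normal subgroup theorem \cite[Ch.~IV]{Ma}, the quotient is finite. Hence
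$\pi_1(X')$ is finite by specialization, and we apply \cite{EM} to the
universal cover of $X'$.
\end{proof}

\begin{rem}
The bound $g\geq2$ is sharp. Let $j$ be the coordinate on the coarse space
of $\cA_1$ and put $f=\sum_{e\geq1}j^{p^{e!}}$. All divided derivatives of
$f$ of positive order are polynomials. So $k[j]+k[j]f$ is a stratified
bundle on the $j$-line. The series $f$ is transcendental by Liouville's
argument, so the pull-back of this bundle to $\cA_1$ has infinite monodromy.
\end{rem}

\section{Curves in the boundary}\label{s:curves}

We use the following facts from \cite[IV.5--6, V.2, V.5]{FC}. There is a
smooth projective admissible cone decomposition whose toroidal
compactification $X=X(n)$ of $\cA_g(n)$ has simple normal crossings boundary
$D$. Let $\pi\colon X\to Y$ be the map to the Satake compactification.
\begin{itemize}
\item[(a)] The boundary $\pi(D)$ has codimension $g\geq2$ in $Y$.
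\item[(b)] There is a divisor $Z=\sum z_jD_j$ with all $z_j>0$ such that
$-Z$ is $\pi$-ample. Indeed, $X$ is the normalized blow-up of $Y$ in an
ideal whose zero set is the boundary.
\item[(c)] The universal abelian scheme extends to a semi-abelian scheme $G$
over $X$. Its Hodge bundle $\E$ satisfies
$\Sym^2\E\cong\Omega_X^1(\log D)$, and a power of $\det\E$ is pulled back
from $Y$.
\end{itemize}
For the varieties of Theorem~\ref{pel}, the corresponding statements are in
\cite[Theorems 6.4.1.1, 7.2.4.1, 7.3.3.4]{La}. The boundary in (a) again has
codimension at least $2$, since the adjoint group is $\Q$-simple and is not
$\mathrm{PGL}_2$ \cite{BB}. In (c), the reduction of the endomorphism ring is
semisimple because $p$ is good. The Kodaira--Spencer isomorphism then
expresses $\Omega^1_X(\log D)$ as a direct sum of tensor products (type A) or
symmetric squares (type C) of direct summands of $\E$.

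In both cases, passing from principal level $n$ to level $nm$ rescales the
lattices at the cusps by $m$. This gives the ramification used in
\S\ref{s:main}.

\begin{prop}\label{curves}
These pairs $(X,D)$ satisfy condition \textup{(K)}.
\end{prop}

\begin{proof}
Fix $i$ and $T\subset D_i$. Let $F$ be a reduced irreducible component of the
geometric generic fibre of $D_i\to\pi(D_i)$. It is projective, it dominates
$D_i$, and $\dim F\geq1$ by (a). The preimage of $T$ has codimension at least
$2$ in $F$. Intersect $F$ with $\dim F-1$ hyperplanes whose coefficients are
independent indeterminates, and normalize a geometric component of the
intersection. This gives a test curve $\nu\colon C\to D_i\setminus T$ that
lies in a geometric fibre of $\pi$. Now (K1) follows from (b).

The torus rank of $G$ is constant on the fibres of $\pi$. Hence $\nu^*G$ is
an extension of an abelian scheme $B$ by a torus \cite[I.2.11]{FC}. We may
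replace $C$ by a finite cover, so we can assume that the torus is split. Then
$\nu^*\E$ is an extension of a trivial bundle by the Hodge bundle of $B$. By
(c), the latter has degree $0$. The Hodge line bundle is ample on moduli
spaces of polarized abelian varieties \cite{MB}, so $B$ becomes constant on a
further finite cover. On this cover $\nu^*\E$ is unipotent. Direct summands,
tensor products and symmetric powers of unipotent bundles are unipotent,
which gives (K2).
\end{proof}

\section{Pole orders}\label{s:poles}

\begin{prop}\label{poles}
If $(X,D)$ satisfies \textup{(K)}, then every stratified bundle $E$ on $U$
has a $\cD$-stable lattice.
\end{prop}

\begin{proof}
Choose any lattice $E_0$. For each $i$, fix a test curve
$\nu_i\colon C_i\to D_i$ that satisfies (K1) and (K2) and avoids the locus
where $E_0$ is not locally free. Put
\[
V_i=\nu_i^*E_0,\qquad c=\max_i\bigl(\mu_{\max}(V_i)-\mu_{\min}(V_i)\bigr),
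\]
where $\mu_{\max}$ and $\mu_{\min}$ are the extreme Harder--Narasimhan slopes.

Fix $m\geq0$. Let $a_j\geq0$ be the least integer such that
$\cD_{\leq m}E_0\subset E_0(a_jD_j)$ at the generic point of $D_j$, and put
$R=\sum a_jD_j$. Since $E_0$ is reflexive, the action of $\cD$ defines a map
\begin{equation}\label{action}
\cD_{\leq m}\otimes_{\cO_X}E_0\longrightarrow E_0(R)
\end{equation}
on all of $X$. The tensor product uses the right $\cO_X$-module structure of
$\cD_{\leq m}$, and the map is linear for the left one.

We claim that $R\leq cZ$. Suppose that $R\neq0$, and choose $i$ so that
$\tau=a_i/z_i>0$ is maximal. By the minimality of $a_i$, the restriction of
\eqref{action} to $D_i$ is non-zero at the generic point. Its pull-back to
$C_i$ is therefore non-zero.

The order filtration on the source of \eqref{action} has graded pieces
\[
\bigl(\Sym^l\Omega^1_X(\log D)\bigr)^\vee\otimes E_0,\qquad 0\leq l\leq m.
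\]
They are locally free along $C_i$. By (K2), the pull-back of the source is
thus an iterated extension of copies of $V_i$. On the first step of this
extension where our map does not vanish, it induces a non-zero homomorphism
$V_i\to V_i\otimes\nu_i^*\cO_X(R)$. Comparing slopes gives
\[
R\cdot C_i\geq\mu_{\min}(V_i)-\mu_{\max}(V_i)\geq-c.
\]
On the other hand, $\tau Z-R$ is effective and does not contain $D_i$. Hence
\[
R\cdot C_i\leq \tau\,Z\cdot C_i\leq-\tau
\]
by (K1). So $\tau\leq c$, which proves the claim.

The constant $c$ does not depend on $m$. The quasi-coherent sheaf $\cD E_0$
is therefore contained in $E_0(\lceil c\rceil Z)$, and so it is coherent. Its
reflexive hull consists of the sections of $\iota_*E$ that lie in $\cD E_0$
at the generic points of $D$. This is a $\cD$-stable lattice.
\end{proof}

\section{Exponents}\label{s:exp}

We begin with the residue formula. Fix $i$ and a closed subset
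$T\subset D_i$ of codimension at least $2$ in $D_i$. Below, $B$ runs through
the irreducible components of the intersections $D_i\cap D_j$ with $j\neq i$.

\begin{lem}\label{residue}
Let $L$ be a line bundle on $D_i\setminus T$ with a compatible action of
$\cD$. Let $\gamma$ be its exponent along $D_i$ and $\gamma_B$ its exponent
along $B$. Then every test curve $\nu\colon C\to D_i\setminus T$ satisfies
\[
\deg\nu^*L+\gamma\,(D_i\cdot C)+\sum_B\gamma_B\,(B\cdot C)=0
\quad\text{in }\Z_p.
\]
\end{lem}

\begin{proof}
Fix $e\geq1$ and choose integers $a\equiv\gamma$ and $b_B\equiv\gamma_B$
modulo $p^e$. The line bundle
\[
L'=L\otimes\cO_X(aD_i)\otimes\cO_{D_i}\Bigl(\sum_Bb_BB\Bigr)
\]
is a $\cD$-module whose exponents are all divisible by $p^e$. We shall show
that $L'$ is a $p^e$-th power. This gives the formula modulo $p^e$, and $e$
is arbitrary.

Let $\cD^{(e)}\subset\cD$ consist of the $\cO_X^{p^e}$-linear operators. At a
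closed point of $D_i\setminus T$, choose centred coordinates as in the
appendix, with $D_i=\{x_1=0\}$. The kernel of the action of $\cD^{(e)}$ on
$\cO_{D_i}$ is generated by $x_1$ and the $\theta_1^{(m)}$ with $0<m<p^e$.
These act as zero on $L'$. So the image of $\cD^{(e)}$ in the matrix algebra
\[
\mathcal R=\mathcal{E}nd_{\cO_{D_i}^{p^e}}(\cO_{D_i})
\]
acts on $L'$. Away from the divisors $B$ this image is all of $\mathcal R$.

We check that $\mathcal R$ preserves $L'$ along the $B$ as well. Let $v$ be a
local generator and put $w=\varepsilon_{2,e}\cdots\varepsilon_{r,e}v$. Each
idempotent $\varepsilon_{j,e}$ acts as the identity on $L'/x_jL'$, so $w$ is
again a generator. It is killed by $\theta_j^{(m)}$ for $2\leq j\leq r$ and
$0<m<p^e$, hence by $\partial_j^{(m)}=x_j^{-m}\theta_j^{(m)}$. By the Leibniz
rule these operators preserve $L'$, and so $L'$ is an $\mathcal R$-module.

By Morita equivalence, $L'$ is the pull-back of a line bundle under the
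$e$-th power of Frobenius. It is therefore a $p^e$-th power.
\end{proof}

\begin{prop}\label{rational}
If $(X,D)$ satisfies \textup{(K)}, then the exponents of every $\cD$-stable
lattice $\Eb$ are rational.
\end{prop}

\begin{proof}
Suppose that some exponent is irrational. Then there is a $\Q$-linear map
$\varphi\colon\Q_p\to\Q$ that vanishes on $\Q$ and is positive on this
exponent. Among the finitely many pairs $(i,\alpha)$ with $\alpha$ an
exponent along $D_i$, choose one for which $\tau=\varphi(\alpha)/z_i$ is
maximal. Then $\tau>0$.

Let $T\subset D_i$ be the locus where $\Eb$ is not locally free. Let
$V_\alpha$ be the summand of $\Eb|_{D_i\setminus T}$ with exponent $\alpha$,
and let $\rho$ be its rank. The line bundle $L=\det V_\alpha$ has exponent
$\gamma=\rho\alpha$ along $D_i$. If $B$ is a component of $D_i\cap D_j$, then
$V_\alpha|_B$ is a direct summand of $\Eb|_B$. So $\gamma_B$ is a sum of
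$\rho$ exponents of $\Eb$ along $D_j$. Therefore
\[
\varphi(\gamma)=\rho\tau z_i,\qquad\varphi(\gamma_B)\leq\rho\tau z_j.
\]
Take a test curve that avoids $T$ and satisfies (K1), and apply $\varphi$ to
the formula of Lemma~\ref{residue}. Since $B\cdot C\geq0$ for all $B$, we get
\[
0=\varphi(\gamma)(D_i\cdot C)+\sum_B\varphi(\gamma_B)(B\cdot C)
\leq\rho\tau\,(Z\cdot C)<0.
\]
This is a contradiction.
\end{proof}

\appendix
\section{Logarithmic differential operators}

The facts in this appendix go back to \cite[\S3]{Gi} and \cite{Ki}. We
include the arguments, because we also apply them to modules supported on the
boundary.

Let $x_1,\dots,x_N$ be local coordinates with $D=\{x_1\cdots x_r=0\}$. Let
$\partial_j^{(m)}$ be the divided derivatives and put
$\theta_j^{(m)}=x_j^m\partial_j^{(m)}$. The products
\[
\prod_{j\leq r}\theta_j^{(m_j)}\prod_{j>r}\partial_j^{(m_j)}
\]
form an $\cO_X$-basis of $\cD$. Those with all $m_j<p^e$ form a basis of
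$\cD^{(e)}$. Moreover,
$\cD_{\leq l}/\cD_{\leq l-1}\cong(\Sym^l\Omega^1_X(\log D))^\vee$.

We have $\theta_j^{(m)}x_j^a=\binom amx_j^a$. So for fixed $j$, the
$\theta_j^{(m)}$ span a copy of the algebra of locally constant functions
$\Z_p\to k$, with $\theta_j^{(m)}$ corresponding to $a\mapsto\binom am$. Those
with $m<p^e$ span the functions on $\Z/p^e$. We write $\varepsilon_{j,e}$ for
the characteristic function of $p^e\Z_p$. It satisfies
$\theta_j^{(m)}\varepsilon_{j,e}=0$ for $0<m<p^e$.

Suppose that $D_i=\{x_1=0\}$. The ring $\cD/x_1\cD$ acts faithfully on
$\bigoplus_{a\geq0}(x_1^a)/(x_1^{a+1})$, and $\theta_1^{(m)}$ acts in degree
$a$ as the scalar $\binom am$. Its class is therefore central and independent
of the coordinates.

Now let $V$ be a $\cD$-module that is a vector bundle on a dense open subset
of $D_i$, for instance the restriction of a $\cD$-stable lattice. The locally
constant functions act $\cO_{D_i}$-linearly on $V$. As $V$ has finite rank,
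this action factors through the functions on a finite subset of $\Z_p$. We
obtain a decomposition into $\cD$-submodules
\[
V=\bigoplus_{\alpha\in\Z_p}V_\alpha,
\]
where $\theta_1^{(m)}$ acts on $V_\alpha$ by $\binom\alpha m$. The $\alpha$
with $V_\alpha\neq0$ are the \emph{exponents along} $D_i$. In the same way,
the operators attached to $D_j$ decompose the restriction of $V$ to a
component $B$ of $D_i\cap D_j$. This defines the exponents along $B$.

Tensor products and exterior powers of $\cD$-modules are $\cD$-modules by the
Leibniz rule, and exponents add by Vandermonde's identity. The module
$\cO_X(aD_i)$ has exponent $-a$ along $D_i$ and exponent $0$ along the other
components.

\begin{lem}\label{extend}
Let $f\colon X'\to X$ be a finite surjective map of smooth varieties that is
\'etale over $U$ and tamely ramified of index $m$ along every divisor above
$D$. Suppose that $E$ has a $\cD$-stable lattice with exponents in
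$\frac1m\Z$. Then $f^*E$ extends to a stratified bundle on $X'$.
\end{lem}

\begin{proof}
It suffices to find a lattice stable under all differential operators at the
generic point of each boundary divisor of $X'$. The reflexive sheaf with
these stalks is then coherent and stable under all differential operators,
so it is a stratified bundle.

\'Etale locally at such a point, $f$ is given by $x_1=t^m$ and is the identity
on the other coordinates. The operator $t^l\partial_t^{(l)}$ corresponds to the
locally constant function $a\mapsto\binom{ma}l$ in the algebra of the
$\theta_1^{(\cdot)}$. Hence the pulled-back lattice $\Lambda$ is stable under
logarithmic operators, and its exponents are the integers $m\alpha$.

After multiplying $\Lambda$ by a negative power of $t$, we may assume that no
exponent is positive. If $\beta<0$ is an exponent, replace $\Lambda$ by the
kernel of $\Lambda\to(\Lambda/t\Lambda)_\beta$. This lattice is again stable.
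The exponent $\beta$ is replaced by $\beta+1$ and the others are unchanged.
After finitely many steps all exponents are $0$.

For every $e$, the idempotent $\varepsilon_e$ attached to $t$ now acts as the
identity on $\Lambda/t\Lambda$. Applying it to a basis of $\Lambda$ gives a
basis killed by $\partial_t^{(l)}$ for $0<l<p^e$. By the Leibniz rule these
operators preserve $\Lambda$. Since $e$ is arbitrary, $\Lambda$ is stable
under all differential operators.
\end{proof}

\end{document}
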